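\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\title{Equilibrium States for Measurable Potentials on Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study equilibrium states of the geodesic flow of a closed negatively curved manifold, for potentials which are functions of the position. The main result is that above an explicit entropy threshold uniqueness requires no regularity. A bounded Borel function on the manifold has at most one ergodic equilibrium state above the threshold, and this state is fully supported and Kolmogorov. On surfaces the threshold is Hausdorff dimension two, and we show that it is optimal.

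In particular, on a closed hyperbolic manifold every continuous function whose maximum exceeds its mean by less than $1/2$ has a unique equilibrium state. On hyperbolic surfaces the constant $1/2$ cannot be increased.
\end{abstract}

\section{Introduction}

Let $(\varphi_t)$ be the geodesic flow on the unit tangent bundle $X$ of a closed manifold $M$ of negative curvature. The equilibrium states of a potential $G:X\to\mathbb R$ are the invariant probabilities which attain the supremum
\begin{equation}\label{var}
P(G)=\sup_{\mu}\Big\{h(\mu)+\int_X G\,d\mu\Big\}.
\end{equation}
Bowen and Ruelle \cite{BR} proved in 1975 that a H\"older potential has exactly one. Much work has gone into weakening the H\"older hypothesis, for maps and for flows. It is enough that the ergodic integrals have bounded distortion on Bowen balls \cite{Bow74,Fra}. In discrete time the distortion may grow slowly \cite{Ber,Pav}. Climenhaga and Thompson \cite{CT} require bounded distortion only along a large family of orbit segments. All these criteria rest on a uniform estimate for the oscillation of ergodic integrals.

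For general potentials some hypothesis of this kind is unavoidable, as the examples of Hofbauer \cite{Hof} and the convexity arguments of Israel \cite{Isr} show. Indeed, potentials with uncountably many ergodic equilibrium states are dense in $C(X)$; see \cite[Proposition 7.4]{CMR} for a recent version. Thus continuity does not prevent phase transitions, however high the temperature.

The potentials of classical mechanics are more special. They have the form $V\circ\pi$, where $\pi:X\to M$ is the projection and $V$ is a function on $M$. They form a nowhere dense subspace of $C(X)$, about which the density result says nothing, while the uniqueness criteria say nothing unless $V$ has some regularity. Is regularity needed for these potentials? As far as we know this has been open even for arbitrarily small continuous functions on a hyperbolic surface, although we have not found the question recorded in print.

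The purpose of this paper is to answer it. We call an ergodic measure \emph{thick} if its entropy falls short of the sum of its positive Lyapunov exponents by less than half of the smallest one. Theorem \ref{main} states that, for $H$ H\"older on $X$ and $V$ bounded and Borel on $M$, the potential $H+V\circ\pi$ has at most one thick ergodic equilibrium state, which is then fully supported and Kolmogorov. In curvature $-1$ it follows that there is no coexistence of phases when $\sup V-\int V\,d\vol<1/2$ (Corollary \ref{half}).

On a surface, thick means of Hausdorff dimension greater than two. Below this dimension the opposite happens: any finite family of ergodic measures can be made to coexist, up to reversal of direction, by a continuous function on $M$ (Theorem \ref{coexist}). Hence the constant $1/2$ is optimal on hyperbolic surfaces (Theorem \ref{sharp}). It also follows that uniqueness for a H\"older potential survives all small perturbations in $C(M)$ if its equilibrium state has dimension greater than two, and does not if the dimension is less than two (Theorem \ref{stable}). The same threshold occurs in the theorem of Ledrappier and Lindenstrauss \cite{LL}, by which invariant measures of dimension greater than two on a surface have absolutely continuous projections. Entropy thresholds for uniqueness also appear in \cite{BCS}, where they come from the finite smoothness of the map.

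The proof combines two ideas with long histories. In Section \ref{sec-av} we use that averaging along geodesics gains half a derivative in $L^2$, which is the dual form of velocity averaging \cite{GLPS}. The averaged potential is then H\"older at each scale outside a set of codimension nearly one. In Section \ref{sec-sp} we exchange the futures of two independent typical orbits at sparse random times. Exchanging parts of two configurations goes back to Bricmont, Lebowitz and Pfister \cite{BLP}, and weighing the entropy of a randomly placed interface against its energy was made rigorous by Simon and Sokal \cite{SS}. In our setting the surface energy is not bounded. The main point is that its expectation is bounded when the exchanges are made at suitably chosen times, because thick measures are too spread out to charge the exceptional sets. Section \ref{sec-co} uses Israel's method \cite{Isr}.

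We do not determine the optimal threshold when $\dim M\ge3$. We also do not prove existence of equilibrium states for $V$ which is not upper semicontinuous.

\section{Preliminaries}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$ and negative sectional curvature. We write $m$ for the Liouville probability and $\vol=\pi_*m$. The strong unstable and stable leaves are $W^u,W^s$, with tangent bundles $E^u,E^s$ and intrinsic distances $d^u,d^s$. For bounded Borel $G$ put $\cE_G(\mu)=h(\mu)+\int G\,d\mu$, and define $P(G)$ and equilibrium states by \eqref{var}.

The entropy is upper semicontinuous and integrates over ergodic decompositions. So almost every ergodic component of an equilibrium state is an equilibrium state, and upper semicontinuous potentials have equilibrium states. A H\"older potential $H$ has a unique one, $\mu_H$, and $h(\mu_H)>0$. We also use \emph{entropy density} \cite[Proposition 5.5]{CLT}: every invariant $\mu$ is a weak limit of ergodic measures $\mu_j$ with $h(\mu_j)\to h(\mu)$.

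\begin{definition}
Let $\mu$ be ergodic, let $\chi^+(\mu)$ be the sum of its positive Lyapunov exponents with multiplicity, and let $\chi^{\min}(\mu)$ be the smallest of them. We say that $\mu$ is thick if
\[
h(\mu)>\chi^+(\mu)-\tfrac12\chi^{\min}(\mu).
\]
\end{definition}

We have $\chi^+(\mu)=\int J^u\,d\mu$, where $J^u=\frac{d}{dt}\big|_{t=0}\log\det(D\varphi_t|E^u)$ is H\"older. When $n=2$, the pointwise dimension of an ergodic $\mu$ is almost everywhere equal to
\begin{equation}\label{dim}
\dim\mu=1+2h(\mu)/\chi^+(\mu),
\end{equation}
see \cite{You,BW}. In this case $\mu$ is thick if and only if $\dim\mu>2$.

We recall the coding by Markov sections \cite{Bow73,Rat,BR}. There are a mixing subshift of finite type $(\Sigma,\sigma)$ over a finite alphabet $\cA$, a H\"older function $\rho>0$ and a H\"older map $p:\Sigma\to X$ with $\varphi_{\rho(x)}p(x)=p(\sigma x)$. The map $(x,t)\mapsto\varphi_tp(x)$, $0\le t<\rho(x)$, is onto and boundedly finite-to-one. Write
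\[
\rho_b=\sum_{j=0}^{b-1}\rho\circ\sigma^j,\qquad
\widehat G(x)=\int_0^{\rho(x)}G(\varphi_tp(x))\,dt,\qquad J=\widehat{J^u}.
\]
The coding has the following properties.
\begin{itemize}
\item[(a)] Every $\sigma$-invariant probability $\hat\nu$ determines a flow invariant probability $\nu$, with $\int G\,d\nu=\int\widehat G\,d\hat\nu/\int\rho\,d\hat\nu$ and $h(\nu)=h(\hat\nu)/\int\rho\,d\hat\nu$. Every ergodic $\mu$ comes from an ergodic $\hat\mu$, which we call a lift.
\item[(b)] The measure $m$ has a lift with $\hat m[x_{-a}\dots x_b]\ge C^{-1}\exp\big(-\sum_{j=-a}^bJ(\sigma^jx)\big)$.
\item[(c)] Suppose that $b\ge0$ and $x_j=y_j$ for all $j\le b$, and let $T=\rho_b(x)$. Then $p(y)=\varphi_s(v)$, where $v\in W^u(p(x))$, $|s|\le Cd^u(v,p(x))$ and $d^u(\varphi_Tv,\varphi_Tp(x))\le C$. The symmetric statement holds for stable leaves.
\end{itemize}
These properties persist in higher block presentations. We may therefore assume that finitely many given locally constant functions depend only on $x_0$. Such a function is identified with a function on $\cA$, and is extended additively to words.

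Given $\ell:\cA\to(0,\infty)$ and an integer $k\ge1$, let $W_k(x)=[-a,b]$, where $a,b\ge0$ are the least integers with $\ell(x_{-a}\dots x_0)\ge k$ and $\ell(x_0\dots x_b)\ge k$. The restriction of $x$ to $W_k(x)$ is its \emph{$k$-block}. Any sequence which agrees with $x$ on $W_k(x)$ has the same $k$-block. Hence the cylinders $[w]$ of the $k$-blocks form a finite partition, which becomes finer as $k$ grows. Moreover
\begin{equation}\label{size}
\frac{k}{\max\ell}-1\le a,b\le\frac{k}{\min\ell},\qquad \ell(w)\le2k+2\max\ell .
\end{equation}
The next lemma is a routine distortion estimate, proved in the appendix.

\begin{lemma}\label{diam}
Let $\mu_1,\mu_2$ be ergodic and $\varepsilon>0$. There is a locally constant $\ell>0$ with
$\int\ell\,d\hat\mu_i\ge\chi^{\min}(\mu_i)\int\rho\,d\hat\mu_i-\varepsilon$ for $i=1,2$, such that $d(p(x),p(y))\le Ce^{-k}$ whenever $x$ and $y$ have the same $k$-block.
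\end{lemma}

\section{Averaging Along Geodesics}\label{sec-av}

Fix a smooth $\kappa\ge0$ with integral one, supported in $[-t_0,t_0]$, where $2t_0$ is less than the injectivity radius. For bounded Borel $V$ on $M$ set
\[
RV=\int\kappa(t)\,V\circ\pi\circ\varphi_t\,dt .
\]
The functions $RV$ and $V\circ\pi$ have the same integral against every invariant measure.

\begin{lemma}\label{average}
Let $V\in C(M)$ with $\|V\|_\infty\le1$, and let $V_r=e^{r^2\Delta}V$ for $0<r\le1$. Then $RV_r\to RV$ uniformly as $r\to0$, and
\[
\|RV_r\|_\infty\le1,\qquad \mathrm{Lip}(RV_r)\le C/r,\qquad \|RV-RV_r\|^2_{L^2(m)}\le Cr,
\]
with $C$ independent of $V$ and $r$.
\end{lemma}

\begin{proof}
All assertions but the last follow from the maximum principle, the uniform convergence $V_r\to V$, and the gradient estimate $\|\nabla V_r\|_\infty\le C/r$ for the heat semigroup.

Let $\kappa_2(t)=\int\kappa(t+s)\kappa(s)\,ds$, a smooth even function. By invariance of $m$, for $U\in C(M)$ we have $\|RU\|_{L^2(m)}^2=\langle BU,U\rangle_{L^2(\vol)}$, where
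\[
BU(x)=c_n\int_{T_xM}\kappa_2(|\zeta|)\,|\zeta|^{1-n}\,U(\exp_x\zeta)\,d\zeta .
\]
This is the localized normal operator of the X-ray transform. It is a pseudodifferential operator of order $-1$, whose symbol in normal coordinates is the Fourier transform of $c_n\kappa_2(|\zeta|)|\zeta|^{1-n}$; compare \cite{SU}. Hence $\|RU\|_{L^2(m)}\le C\|U\|_{H^{-1/2}}$.

Expand $V$ in eigenfunctions of $-\Delta$, with eigenvalues $\lambda_j$ and coefficients $v_j$. Since $(1-e^{-u})^2\le u^{1/2}$ for $u\ge0$,
\[
\|V-V_r\|^2_{H^{-1/2}}=\sum_j(1+\lambda_j)^{-1/2}(1-e^{-r^2\lambda_j})^2|v_j|^2\le r\|V\|^2_{L^2}\le r.\qedhere
\]
\end{proof}

We now translate this estimate to the symbolic space.

\begin{definition}
Let $\ell>0$ and $\psi$ be functions on $\cA$, and let $C_0,\delta>0$. A bounded function $F$ on $\Sigma$ is tame for these data if $F=\sum_{k\ge1}D_k$ pointwise, where $D_k$ depends only on the $k$-block, $|D_k|\le C_0$, and
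\begin{equation}\label{tame}
\sum_{w:\ |D_k(w)|>C_0e^{-\delta k}}e^{-\psi(w)}\le C_0e^{-\delta k}.
\end{equation}
The sum runs over $k$-blocks. Those which occur in it are called exceptional.
\end{definition}

\begin{proposition}\label{prop-tame}
Let $\mu_1,\mu_2$ be thick and let $H$ be H\"older on $X$. In a suitable block presentation there are $\ell,\psi,C_0,\delta$ such that
\begin{equation}\label{gap}
h(\hat\mu_i)>\int\psi\,d\hat\mu_i\qquad(i=1,2),
\end{equation}
and such that $\widehat H$ and all the functions $\widehat{RV}$, with $V\in C(M)$ and $\|V\|_\infty\le1$, are tame.
\end{proposition}

\begin{proof}
Take $\ell$ from Lemma \ref{diam} and a locally constant $J'$ with $J\le J'\le J+\varepsilon$. By thickness and (a), if $\varepsilon$ is small then $h(\hat\mu_i)>\int(J'-\ell/2)\,d\hat\mu_i$. Choose $\delta\in(0,1/4)$ so small that
\[
\psi=J'-(\tfrac12-2\delta)\ell
\]
satisfies \eqref{gap}, and that the H\"older functions $\rho$ and $\widehat H$ oscillate by at most $Ce^{-\delta k}$ on the cylinder of any $k$-block. The latter is possible by \eqref{size}. Then $\widehat H$ is tame, with no exceptional blocks, if $C_0$ is large.

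Given $V$, let $r_k=e^{-(1-\delta)k}$ and $U_k=\widehat{RV_{r_k}}$. By Lemmas \ref{diam} and \ref{average}, the oscillation of $U_k$ on the cylinder of a $k$-block is at most
\[
C\big(e^{-k}/r_k+e^{-\delta k}\big)=2Ce^{-\delta k}.
\]
Let $F_k$ be equal on each such cylinder to the supremum of $U_k$ over it. Put $F_0=0$ and $D_k=F_k-F_{k-1}$. The $D_k$ are uniformly bounded and their sum is $\widehat{RV}$.

If $C_0$ is large, no $1$-block is exceptional, and $|U_k-U_{k-1}|>e^{-\delta k}$ on the whole cylinder of every exceptional $k$-block. The Cauchy--Schwarz inequality, (a) and Lemma \ref{average} give $\int|U_k-U_{k-1}|^2d\hat m\le Cr_k$. By Chebyshev's inequality,
\[
\sum_{w\text{ exceptional}}\hat m[w]\le Ce^{-(1-3\delta)k}.
\]
By (b) and \eqref{size}, every $k$-block satisfies $e^{-\psi(w)}\le Ce^{(1-4\delta)k}\,\hat m[w]$. These two estimates give \eqref{tame} after enlarging $C_0$. No constant depends on $V$.
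\end{proof}

\section{Splicing and the Gain of Entropy}\label{sec-sp}

This section concerns only the shift, so we omit the hats. Fix $g\ge1$ and, for each pair of letters $e,e'$, a word $c(e,e')$ of length $g$ such that $e\,c(e,e')\,e'$ is admissible. Such \emph{connecting words} exist for all large $g$, by mixing. The \emph{splice} $x*y\in\Sigma$ agrees with $x$ on $(-\infty,-1]$, with $c(x_{-1},y_g)$ on $[0,g)$, and with $y$ on $[g,\infty)$.

\begin{theorem}\label{splice}
Fix $\ell,\psi,C_0,\delta$. Let $\mu_1,\mu_2$ be ergodic measures on $\Sigma$ with $h(\mu_i)>\int\psi\,d\mu_i$, and let $\bar\mu=(\mu_1+\mu_2)/2$. Suppose that the law $Q$ of $x*y$ under $\mu_1\times\mu_2$ is not absolutely continuous with respect to $\bar\mu$. Then for every $A>0$ there is an invariant probability $\nu$ such that
\[
h(\nu)-h(\bar\mu)>A\sup_{F\text{ tame}}\Big|\int F\,d\nu-\int F\,d\bar\mu\Big|.
\]
\end{theorem}

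\begin{proof}
Choose a Borel set $E_0$ with $\bar\mu(E_0)=0$ and $Q(E_0)=4\varepsilon>0$.

\medskip
\emph{Step 1: good places for an exchange.}
Let $I_i(x)=-\log\mu_i([x_0]\mid x_{-1},x_{-2},\dots)$, so that $\int I_i\,d\mu_i=h(\mu_i)$. For every finite set $S\subset\mathbb Z$ and every $w\in\cA^S$,
\begin{equation}\label{mart}
\int 1_{\{x|_S=w\}}\exp\Big(\sum_{j\in S}I_i(\sigma^jx)\Big)\,d\mu_i\le1 .
\end{equation}
Indeed, let $j=\max S$. The conditional expectation of $1_{\{x_j=w_j\}}e^{I_i(\sigma^jx)}$ given $(x_t)_{t<j}$ is at most one, and the other factors depend only on $(x_t)_{t<j}$. So \eqref{mart} follows by induction.

Fix $\eta>0$ with $h(\mu_i)>\int\psi\,d\mu_i+\eta$ for $i=1,2$. Let $\Gamma_i$ be the set of $x$ such that
\begin{equation}\label{good}
\sum_{j\in S}\big(I_i(\sigma^jx)-\psi(x_j)-\eta\big)\ge-B
\end{equation}
for every finite interval $S$ with $\min S=g$ or $\max S=-1$. By Birkhoff's theorem we can fix $B>0$ so that $\mu_i(\Gamma_i)\ge1-\varepsilon/2$. Put $B'=B+g(\|\psi\|_\infty+\eta)$.

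\medskip
\emph{Step 2: construction of $\nu$.}
Let $K\ge2$ be an integer, to be chosen at the end. Take a clopen set $E$ with
\[
(\mu_1+\mu_2)(E)<\varepsilon/K,\qquad Q(E)>3\varepsilon .
\]
Take an integer $N>\max\{2g,(B'+\log2)/\eta\}$ such that $E$ depends only on the coordinates in $(-N/2,N/2)$. Let $L=(K+1)N$.

Consider independent random variables: $x$ with law $\mu_1$, $y$ with law $\mu_2$, indices $\xi_i$ ($i\in\mathbb Z$) uniform on $\{1,\dots,K\}$, and a fair bit $\theta_0$. The sites $s_i=iL+\xi_iN$ are the \emph{candidates}. A candidate $s$ is \emph{active} if $\sigma^sx\in\Gamma_1$ and $\sigma^sy\in\Gamma_2$, and in that case $[s,s+g)$ is a \emph{junction}. Given $\xi$, each candidate is active with probability at least $1-\varepsilon$.

Extend $\theta_0$ to $(\theta_t)\in\{0,1\}^{\mathbb Z}$ by requiring that $\theta_t\ne\theta_{t-1}$ exactly when $t$ is active. Outside the junctions define
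\[
(z_t,z'_t)=(x_t,y_t)\ \text{ if }\theta_t=0,\qquad (z_t,z'_t)=(y_t,x_t)\ \text{ if }\theta_t=1 .
\]
On a junction $[s,s+g)$, let $z$ be $c(z_{s-1},z_{s+g})$ and let $z'$ be $c(z'_{s-1},z'_{s+g})$. Then $z,z'\in\Sigma$, and they have the same law. The whole process is stationary under translation by $L$; call this translation $T$. Let $\nu$ be the average of the laws of $\sigma^tz$ for $0\le t<L$. It is $\sigma$-invariant, and the entropy of the law of $z$ under $\sigma^L$ is $Lh(\nu)$.

\medskip
\emph{Step 3: entropy.}
Let $\mathcal P$ be the partition according to $(z,z')$ on $[0,L)$, so that $h(T,\mathcal P)\le2Lh(\nu)$. Call $j\in\{1,\dots,K\}$ \emph{flagged} if $\sigma^{jN}z\in E$ or $\sigma^{jN}z'\in E$. This is a $\mathcal P$-measurable event.

Condition on $\xi_0$. If $j\ne\xi_0$, the interval $jN+(-N/2,N/2)$ meets no junction, and on it $(z,z')$ is $(x,y)$ or $(y,x)$. So $j$ is flagged with probability less than $\varepsilon/K$. If $s_0$ is active, then one of $\sigma^{s_0}z,\sigma^{s_0}z'$ agrees with $(\sigma^{s_0}x)*(\sigma^{s_0}y)$ on $(-N/2,N/2)$. So $\xi_0$ is flagged with probability greater than $2\varepsilon$. Therefore, with probability at least $\varepsilon$, the index $\xi_0$ is the only flagged one. Fano's inequality gives
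\[
H(\xi_0\mid\mathcal P)\le\log2+(1-\varepsilon)\log K .
\]

Let $\mathcal R$ record $\xi_0$, $\theta_0$, whether $s_0$ is active, and the symbols of $x$ and $y$ on $[s_0,s_0+g)$. The partition $\mathcal P\vee\mathcal R$ determines $\xi_0$ and the restrictions of $x$ and $y$ to $[0,L)$. Hence
\[
2Lh(\bar\mu)+\log K\le h(T,\mathcal P\vee\mathcal R)\le h(T,\mathcal P)+H(\mathcal R\mid\mathcal P).
\]
With $C_1=\log(8|\cA|^{2g})$ we obtain
\begin{equation}\label{entropy}
2L\big(h(\nu)-h(\bar\mu)\big)\ge\varepsilon\log K-C_1 .
\end{equation}

\medskip
\emph{Step 4: blocks which meet a junction.}
For $u\in\{x,y,z,z'\}$ let $\mathcal J(u,t,k)$ be the event that $t+W_k(\sigma^tu)$ meets a junction. We claim that, for every $k$-block $w$,
\begin{equation}\label{frost}
\mathbb P\big(\sigma^tu\in[w],\ \mathcal J(u,t,k)\mid\xi\big)\le C_2e^{-\psi(w)},\qquad C_2=8e^{3B'}.
\end{equation}

Translate $w$ by $t$, and let $W$ be the interval on which it is then defined. Given $\xi$, let $q$ be the number of candidates $s$ for which $[s,s+g)$ meets $W$. Then $q\le|W|/N+2$. A \emph{pattern} specifies which of these candidates are active, and the value of $\theta$ at $\min W$. There are at most $2^{q+1}$ patterns.

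Fix a pattern with at least one active candidate. It divides $W$ into at most $qg$ junction sites, a set $S_1$ on which $u$ copies $x$, and a set $S_2$ on which $u$ copies $y$. Together $S_1$ and $S_2$ consist of at most $q+1$ intervals. Each of these begins just after a junction or ends just before one, so \eqref{good} applies to it. Thus, if the pattern occurs and $u|_W=w$, then $x=w$ on $S_1$, $y=w$ on $S_2$, and
\[
\sum_{j\in S_1}I_1(\sigma^jx)+\sum_{j\in S_2}I_2(\sigma^jy)\ge\psi(w)+\eta|W|-(q+1)B'.
\]
The variables $x,y,\xi$ are independent. By \eqref{mart} and Markov's inequality, the last three conditions hold with conditional probability at most $\exp(-\psi(w)-\eta|W|+(q+1)B')$. Summing over the patterns bounds the left side of \eqref{frost} by
\[
\exp\big(-\psi(w)-\eta|W|+(|W|/N+3)(B'+\log2)\big).
\]
The choice of $N$ now gives \eqref{frost}.

\medskip
\emph{Step 5: energy.}
Let $F=\sum D_k$ be tame. Separating the exceptional blocks from the others, and using \eqref{tame} and \eqref{frost}, we get
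\begin{equation}\label{oneterm}
\mathbb E\big(|D_k(\sigma^tu)|\,1_{\mathcal J(u,t,k)}\mid\xi\big)\le(C_0+C_0^2C_2)\,e^{-\delta k}.
\end{equation}
By \eqref{size}, the left side vanishes unless $t$ is within distance $k/\min\ell+g$ of a candidate. There is one candidate per period, so the expected number of such $t\in[0,L)$ is at most $2k/\min\ell+2g+1$.

If $t$ is outside the junctions, pair each of $z,z'$ with the sequence $x$ or $y$ which it copies at $t$. Suppose that the interval $t+W_k(\sigma^tu)$ avoids the junctions for one member $u$ of a pair. Then the two members agree on this interval and have the same $k$-block at $t$, so their terms $D_k$ are equal. If $t$ is in a junction, all the events $\mathcal J(u,t,k)$ occur. In both cases
\[
\big|F(\sigma^tz)+F(\sigma^tz')-F(\sigma^tx)-F(\sigma^ty)\big|\le\sum_{k\ge1}\sum_u|D_k(\sigma^tu)|\,1_{\mathcal J(u,t,k)} .
\]
Sum over $0\le t<L$ and take expectations. By \eqref{oneterm},
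\begin{equation}\label{energy}
2L\Big|\int F\,d\nu-\int F\,d\bar\mu\Big|\le4(C_0+C_0^2C_2)\sum_{k\ge1}\Big(\frac{2k}{\min\ell}+2g+1\Big)e^{-\delta k}=:C_3 .
\end{equation}
The constants $\varepsilon,C_1,C_3$ do not depend on $K$, $N$ or $F$. Choose $K$ with $\varepsilon\log K>C_1+AC_3$. The theorem follows from \eqref{entropy} and \eqref{energy}.
\end{proof}

\section{Uniqueness Theorem for Thick Equilibrium States}

In this section $G=H+V\circ\pi$, where $H$ is H\"older on $X$ and $V$ is bounded and Borel on $M$. The measure given by Theorem \ref{splice} works for all tame functions at once. This allows us to pass from continuous to Borel functions.

\begin{proposition}\label{ac}
Let $\mu_1,\mu_2$ be thick ergodic equilibrium states of $G$, possibly equal. Work in the presentation given by Proposition \ref{prop-tame}. For every choice of connecting words, the law of $x*y$ under $\hat\mu_1\times\hat\mu_2$ is absolutely continuous with respect to $\hat\mu_1+\hat\mu_2$.
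\end{proposition}

\begin{proof}
Subtract a constant from $H$ so that $P(G)=0$; this only changes $C_0$ and $\delta$. Let $F=\widehat H+\widehat{RV}$ and $\bar\mu=(\hat\mu_1+\hat\mu_2)/2$. By (a), every $\sigma$-invariant probability $\hat\nu$ satisfies
\begin{equation}\label{zero}
h(\hat\nu)+\int F\,d\hat\nu=\cE_G(\nu)\int\rho\,d\hat\nu\le0,
\end{equation}
with equality for $\hat\mu_1$ and $\hat\mu_2$, and hence for $\bar\mu$.

Suppose that the conclusion fails. Apply Theorem \ref{splice} with $A=1+\|V\|_\infty$ to obtain $\hat\nu$, and let $D$ be the supremum in that theorem. The map
\[
U\longmapsto\int\widehat{RU}\,d(\hat\nu-\bar\mu),
\]
defined on bounded Borel functions on $M$, is integration against a finite signed Borel measure. By Proposition \ref{prop-tame} its norm on $C(M)$ is at most $D$, so this measure has total variation at most $D$. Since $\widehat H$ is also tame,
\[
\Big|\int F\,d(\hat\nu-\bar\mu)\Big|\le(1+\|V\|_\infty)D<h(\hat\nu)-h(\bar\mu).
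\]
This contradicts \eqref{zero}.
\end{proof}

Proposition \ref{ac} plays the role of the Lanford--Ruelle theorem \cite{LR}, although $G$ need not define a continuous specification. In the last part of the next proof we follow the usual route from product structure to mixing, as in Babillot \cite{Bab}.

\begin{theorem}\label{main}
Let $H$ be H\"older on $X$ and let $V$ be a bounded Borel function on $M$. Then $H+V\circ\pi$ has at most one thick ergodic equilibrium state. If it exists, it has full support and the flow is Kolmogorov with respect to it.
\end{theorem}

\begin{proof}
Suppose that $\mu_1\ne\mu_2$ are two such states. Almost surely, $x*y$ has the word frequencies of $\hat\mu_1$ in the past and those of $\hat\mu_2\ne\hat\mu_1$ in the future. The set of such sequences is null for both lifts, contradicting Proposition \ref{ac}.

Now let $\mu$ be the thick ergodic equilibrium state, and apply the proposition with $\hat\mu_1=\hat\mu_2=\hat\mu$. Given an admissible word $w$, choose connecting words which all contain $w$. Then $x*y$ always contains $w$, so $\hat\mu[w]>0$. Hence $\hat\mu$ and $\mu$ have full support.

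Let $f$ be the indicator of a set in the Pinsker $\sigma$-algebra of $(\varphi_1,\mu)$. By \cite[Theorem B]{LY}, $f$ agrees almost everywhere with a function constant on the leaves $W^u$, and also with a function constant on the leaves $W^s$. Define $f_x\in L^\infty(\mathbb R)$ by $f_x(t)=f(\varphi_tp(x))$. For $\hat\mu$-almost every $x$, the three functions agree at $\varphi_tp(x)$ for almost every $t$. By Proposition \ref{ac} the same is true of $z=x*y$, for almost every pair $(x,y)$.

The series
\[
\alpha=\sum_{j\ge1}\big(\rho(\sigma^{-j}z)-\rho(\sigma^{-j}x)\big),\qquad
\beta=\sum_{j\ge0}\big(\rho(\sigma^jz)-\rho(\sigma^jy)\big)
\]
converge uniformly and define continuous functions of $(x,y)$. We have $\varphi_{-\alpha}p(z)\in W^u(p(x))$ and $\varphi_\beta p(z)\in W^s(p(y))$. Therefore $f_x=f_z(\cdot-\alpha)$ and $f_y=f_z(\cdot+\beta)$ for almost every $(x,y)$. Fixing a suitable $y$, we find a continuous function $\tau$ on $\Sigma$ such that
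\[
f_x=f_y(\cdot+\tau(x))\quad\text{for $\hat\mu$-almost every }x .
\]

Let $\Lambda$ be the closed group of periods of $f_y$. Since $f_{\sigma x}=f_x(\cdot+\rho(x))$, the continuous function $\rho+\tau-\tau\circ\sigma$ takes values in $\Lambda$ almost everywhere. By full support it does so everywhere. Thus $\rho_j(x)\in\Lambda$ whenever $\sigma^jx=x$. The coding is boundedly finite-to-one, so a fixed integer multiple of the length of every closed geodesic lies in $\Lambda$. The geodesic flow is topologically mixing, so these lengths lie in no discrete subgroup \cite{Bow72}. Hence $\Lambda=\mathbb R$, and $f$ is constant almost everywhere. The Pinsker $\sigma$-algebra is therefore trivial.
\end{proof}

\section{Coexistence Below Dimension Two}\label{sec-co}

In this section $M$ is a surface. Let $\iota(v)=-v$ and $\check\mu=\iota_*\mu$. The measures $\mu$ and $\check\mu$ have the same entropy and the same projection, so a function on $M$ cannot distinguish them. We first show that, when $\dim\mu<2$, it can distinguish them from all other ergodic measures.

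\begin{lemma}\label{thin}
Let $\mu$ be ergodic with $\dim\mu<2$, and let $\alpha>0$. There is a compact set $Z\subset M$ such that $\pi_*\mu(Z)>1-\alpha$, and $\pi_*\nu(Z)=0$ for every ergodic $\nu\notin\{\mu,\check\mu\}$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of $\mu$-generic vectors at which the pointwise dimension of $\mu$ equals $\dim\mu$. It is Borel and flow invariant, $\mu(Y)=1$, and $\dim_HY\le\dim\mu<2$ by \cite[Proposition 2.1]{You}. Let $Z$ be the projection of a compact subset of $Y$ of measure greater than $1-\alpha$.

Take $v\notin Y\cup\iota Y$, let $\gamma(t)=\pi(\varphi_tv)$, and let $I$ be a short open interval. The unit vectors based on $\gamma(I)$ and different from $\pm\gamma'$ form a surface $S\subset X$ transverse to the flow. Each of its points has a neighbourhood $S_0$ in $S$ such that $(w,t)\mapsto\varphi_tw$ is bi-Lipschitz on $S_0\times(-t_1,t_1)$, for some $t_1>0$. Since $Y$ is invariant,
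\[
\dim_H(Y\cap S_0)+1\le\dim_H\big((Y\cap S_0)\times(-t_1,t_1)\big)\le\dim\mu .
\]
Hence $\dim_H(Y\cap S)\le\dim\mu-1<1$. The vectors $\pm\gamma'(t)$ do not belong to $Y$, so $\gamma(I)\cap Z\subset\pi(Y\cap S)$. It follows that $\gamma(t)\notin Z$ for almost every $t$.

If $\nu\notin\{\mu,\check\mu\}$ is ergodic, then $\nu(Y\cup\iota Y)=0$. By invariance and Fubini's theorem, $\pi_*\nu(Z)=\int\!\int_0^11_Z(\pi\varphi_tv)\,dt\,d\nu(v)=0$.
\end{proof}

\begin{theorem}\label{coexist}
Let $H\in C(X)$. Let $\mu_1,\dots,\mu_q$ be ergodic measures of dimension less than two, such that the sets $\{\mu_i,\check\mu_i\}$ are pairwise disjoint. Put $c=\max_i\big(P(H)-\cE_H(\mu_i)\big)$. For every $\varepsilon>0$ there is $V\in C(M)$ with $-\varepsilon\le V\le c+\varepsilon$ such that, for each $i$, at least one of $\mu_i,\check\mu_i$ is an equilibrium state of $H+V\circ\pi$.
\end{theorem}

\begin{proof}
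Replace $\mu_i$ by $\check\mu_i$ whenever this increases $\cE_H$, and let $c_i=P(H)-\cE_H(\mu_i)\in[0,c]$. Fix a small $\alpha>0$, take $Z_i$ from Lemma \ref{thin}, and set $U=\max_ic_i1_{Z_i}$. For ergodic $\nu$, the integral $\int U\,d\pi_*\nu$ is at most $c_i$ if $\nu\in\{\mu_i,\check\mu_i\}$, and is zero if $\nu$ is in none of these sets. Hence $P(H+U\circ\pi)\le P(H)$.

The function $U$ is a decreasing limit of continuous functions bounded by $c$. The corresponding free energies are upper semicontinuous on the compact set of invariant measures, so their maxima converge to the maximum of their limit. Thus there is $V_0\in C(M)$ with $U\le V_0\le c$ and $P(H+V_0\circ\pi)\le P(H)+\alpha$.

Let $\bar\mu=q^{-1}\sum\mu_i$. Then $\cE_{H+V_0\circ\pi}(\bar\mu)\ge P(H)-\alpha c$. So, with $\beta=\alpha(1+c)$, the continuous convex function $\Phi(V)=P(H+V\circ\pi)$ on $C(M)$ satisfies
\[
\Phi(V)\ge\Phi(V_0)+\int(V-V_0)\,d\pi_*\bar\mu-\beta\qquad\text{for all }V .
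\]
By the Br\o ndsted--Rockafellar theorem \cite{BrR}, there are $V\in C(M)$ and a subgradient $\omega$ of $\Phi$ at $V$ such that
\[
\|V-V_0\|_\infty\le\sqrt\beta,\qquad\|\omega-\pi_*\bar\mu\|\le\sqrt\beta .
\]
By the Hahn--Banach theorem, $\omega=\pi_*\nu$ for a subgradient $\nu$ of $P$ at $H+V\circ\pi$. Since the entropy is affine and upper semicontinuous, Legendre duality shows that $\nu$ is an equilibrium state.

If $\alpha$ is small, then $\sqrt\beta\le\varepsilon$ and $\pi_*\nu(Z_i)\ge(1-\alpha)/q-\sqrt\beta>0$ for every $i$. By Lemma \ref{thin}, the ergodic decomposition of $\nu$ gives positive weight to $\{\mu_i,\check\mu_i\}$. So one of these two measures is an equilibrium state.
\end{proof}

\section{Applications}

\subsubsection*{Absence of Coexistence at High Temperature}

\begin{corollary}\label{half}
Suppose that the sectional curvature of $M$ is at most $-a^2$, with $a>0$. Let $V$ be a bounded Borel function with
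\[
\sup V-\int V\,d\vol<a/2 .
\]
Then $-J^u+V\circ\pi$ has at most one equilibrium state, and exactly one if $V$ is upper semicontinuous. It is fully supported and Kolmogorov. In constant curvature $-1$ the same holds for $V\circ\pi$, with $a=1$.
\end{corollary}

\begin{proof}
We have $h(m)=\chi^+(m)$. Comparing an ergodic equilibrium state $\mu$ with $m$ gives
\[
\chi^+(\mu)-h(\mu)\le\sup V-\int V\,d\vol<a/2 .
\]
By Rauch's comparison theorem $\chi^{\min}(\mu)\ge a$, so $\mu$ is thick. Now apply Theorem \ref{main} and the ergodic decomposition. In curvature $-1$ the function $J^u$ has integral $n-1$ against every invariant probability, so it does not affect equilibrium states.
\end{proof}

For instance, in curvature $-1$ the corollary applies to $\beta1_Z$, for any closed set $Z\subset M$ and $0\le\beta<1/2$.

\subsubsection*{Optimality of the Constant}

\begin{theorem}\label{sharp}
Let $M$ be a closed surface of curvature $-1$, let $\varepsilon>0$ and let $q\ge2$. There is $V\in C(M)$ with $\max V-\int V\,d\vol<1/2+\varepsilon$ such that $V\circ\pi$ has at least $q$ ergodic equilibrium states.
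\end{theorem}

\begin{proof}
Apply entropy density to convex combinations of $m$ and a periodic orbit measure. This gives ergodic $\mu_1,\dots,\mu_q$ with distinct entropies in $(1/2-\varepsilon/3,1/2)$. By \eqref{dim} their dimensions are less than two. Apply Theorem \ref{coexist} with $H=0$ and with $\varepsilon/3$ in place of $\varepsilon$. Since $P(0)=1$, we have $c<1/2+\varepsilon/3$, and so $\max V-\min V<1/2+\varepsilon$.
\end{proof}

\begin{remark}
For this $V$, Corollary \ref{half} gives a unique equilibrium state for $\beta V\circ\pi$ whenever $0\le\beta\le(1+2\varepsilon)^{-1}$, while uniqueness fails at $\beta=1$. So the corollary covers potentials which satisfy no uniqueness criterion that is invariant under multiplication by positive constants, such as Bowen's.
\end{remark}

\begin{remark}
For Borel functions the strict inequality is needed. By \cite{HJJL}, a closed hyperbolic surface carries an ergodic $\mu$ with $h(\mu)=1/2$ whose projection gives full measure to a Borel set $Z$ of zero area. By \cite{LL}, ergodic measures of entropy greater than $1/2$ give $\pi^{-1}Z$ measure zero. Hence $\frac12 1_Z\circ\pi$ has pressure one, and both $m$ and $\mu$ are equilibrium states.
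\end{remark}

\subsubsection*{Stability of Uniqueness for H\"older Potentials}

\begin{theorem}\label{stable}
Let $M$ be a surface and let $H$ be H\"older on $X$.
\begin{itemize}
\item[(i)] If $\dim\mu_H>2$, then $H+V\circ\pi$ has a unique equilibrium state for every $V\in C(M)$ of sufficiently small uniform norm.
\item[(ii)] If $\dim\mu_H<2$, there are $V\in C(M)$ of arbitrarily small uniform norm for which $H+V\circ\pi$ has at least two equilibrium states.
\end{itemize}
\end{theorem}

\begin{proof}
(i) If $\cE_H(\nu_j)\to P(H)$, then $\nu_j\to\mu_H$ by upper semicontinuity and the uniqueness of $\mu_H$. Consequently $h(\nu_j)\to h(\mu_H)$ and $\chi^+(\nu_j)\to\chi^+(\mu_H)$ when the $\nu_j$ are ergodic. So there is $\varepsilon>0$ such that every ergodic $\nu$ with $\cE_H(\nu)\ge P(H)-2\varepsilon$ is thick. If $\|V\|_\infty\le\varepsilon$, every equilibrium state of $H+V\circ\pi$ satisfies this inequality. Theorem \ref{main} now applies.

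(ii) Let $\nu_0$ be a periodic orbit measure, and apply entropy density to $(1-t)\mu_H+t\nu_0$ with $t>0$ small. For any $\varepsilon>0$ this gives an ergodic $\nu$ with $h(\nu)<h(\mu_H)$, $\dim\nu<2$ and $\cE_H(\nu)>P(H)-\varepsilon$. Theorem \ref{coexist}, applied to $\mu_H$ and $\nu$, gives the required $V$ with $\|V\|_\infty\le2\varepsilon$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{diam}. For surfaces a similar estimate is in \cite[Section 3]{HJJL}.

\begin{proof}[Proof of Lemma \ref{diam}]
For $N\ge1$ put
\[
A^u_N(x)=\big\|D\varphi_{-\rho_N(x)}|E^u(p(\sigma^Nx))\big\|,\qquad
A^s_N(x)=\big\|D\varphi_{\rho_N(x)}|E^s(p(x))\big\|,
\]
and let $\lambda_N=-N^{-1}\log\max\{A_N^u,A_N^s\}$. These functions are continuous, uniformly bounded, and positive for large $N$. The negative Lyapunov exponents of the geodesic flow are the opposites of the positive ones. So the theorems of Oseledets and Birkhoff give $\lambda_N\to\chi^{\min}(\mu_i)\int\rho\,d\hat\mu_i$ almost everywhere with respect to $\hat\mu_i$. Fix a large $N$ and a locally constant $\ell$ with $0<\ell\le\lambda_N$, uniformly close to $\lambda_N$. Then $\ell$ satisfies the required integral inequalities. From now on constants may depend on $N$.

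Let $W_k(x)=[-a,b]$, and suppose first that $y$ agrees with $x$ on $(-\infty,b]$. Take $v$ and $T$ as in (c). Join $\varphi_Tp(x)$ to $\varphi_Tv$ by a curve of length at most $C$ in their unstable leaf. For $0\le j\le b$, let $l_j$ be the length of its image under $\varphi_{\rho_j(x)-T}$. This image starts at $p(\sigma^jx)$, and $l_j\le Ce^{-c(b-j)}$ for some $c>0$. Since $E^u$ is H\"older, there is $c'>0$ such that
\[
l_j\le A^u_N(\sigma^jx)\exp\big(Ce^{-c'(b-j)}\big)\,l_{j+N}\qquad(0\le j\le b-N).
\]
Iterating along the residue class of $i$ modulo $N$, and absorbing the end terms in the constant, we get
\[
l_0\le C\exp\Big(-N\sum_{0\le j\le b,\ j\equiv i}\lambda_N(\sigma^jx)\Big)\qquad(0\le i<N).
\]
The geometric mean of these $N$ inequalities gives $l_0\le Ce^{-\ell(x_0\dots x_b)}\le Ce^{-k}$. By (c), $d(p(x),p(y))\le Ce^{-k}$. The same argument with $A^s_N$ applies when $y$ agrees with $x$ on $[-a,\infty)$.

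Finally, suppose that $x$ and $y$ have the same $k$-block. Let $z_j=x_j$ for $j\le0$ and $z_j=y_j$ for $j\ge0$. Then $z$ agrees with $x$ on $(-\infty,b]$ and with $y$ on $[-a,\infty)$. The lemma follows from the triangle inequality.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bab} M. Babillot, On the mixing property for hyperbolic systems, Israel J. Math. 129 (2002).
\bibitem{BW} L. Barreira and C. Wolf, Dimension and ergodic decompositions for hyperbolic flows, Discrete Contin. Dyn. Syst. 17 (2007).
\bibitem{Ber} H. Berbee, Uniqueness of Gibbs measures and absorption probabilities, Ann. Probab. 17 (1989).
\bibitem{Bow72} R. Bowen, Periodic orbits for hyperbolic flows, Amer. J. Math. 94 (1972).
\bibitem{Bow73} R. Bowen, Symbolic dynamics for hyperbolic flows, Amer. J. Math. 95 (1973).
\bibitem{Bow74} R. Bowen, Some systems with unique equilibrium states, Math. Systems Theory 8 (1974/75).
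\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, Invent. Math. 29 (1975).
\bibitem{BLP} J. Bricmont, J. L. Lebowitz and C.-E. Pfister, On the equivalence of boundary conditions, J. Stat. Phys. 21 (1979).
\bibitem{BrR} A. Br\o ndsted and R. T. Rockafellar, On the subdifferentiability of convex functions, Proc. Amer. Math. Soc. 16 (1965).
\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, Ann. of Math. 195 (2022).
\bibitem{CMR} S. Cantrell, D. Mart\'inez-Granado and E. Reyes, A geometric correspondence for reparameterizations of geodesic flows, arXiv:2605.02585.
\bibitem{CT} V. Climenhaga and D. J. Thompson, Unique equilibrium states for flows and homeomorphisms with non-uniform structure, Adv. Math. 303 (2016).
\bibitem{CLT} D. Constantine, J.-F. Lafont and D. J. Thompson, The weak specification property for geodesic flows on CAT($-1$) spaces, Groups Geom. Dyn. 14 (2020); arXiv:1606.06253.
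\bibitem{Fra} E. Franco, Flows with unique equilibrium states, Amer. J. Math. 99 (1977).
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).
\bibitem{Hof} F. Hofbauer, Examples for the nonuniqueness of the equilibrium state, Trans. Amer. Math. Soc. 228 (1977).
\bibitem{HJJL} R. Hovila, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and F. Ledrappier, Singularity of projections of 2-dimensional measures invariant under the geodesic flow, Comm. Math. Phys. 312 (2012).
\bibitem{Isr} R. B. Israel, Convexity in the Theory of Lattice Gases, Princeton University Press, 1979.
\bibitem{LR} O. E. Lanford and D. Ruelle, Observables at infinity and states with short range correlations in statistical mechanics, Comm. Math. Phys. 13 (1969).
\bibitem{LL} F. Ledrappier and E. Lindenstrauss, On the projections of measures invariant under the geodesic flow, Int. Math. Res. Not. 2003, no. 9.
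\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, Ann. of Math. 122 (1985).
\bibitem{Pav} R. Pavlov, On non-uniform specification and uniqueness of the equilibrium state in expansive systems, Nonlinearity 32 (2019).
\bibitem{Rat} M. Ratner, Markov partitions for Anosov flows on $n$-dimensional manifolds, Israel J. Math. 15 (1973).
\bibitem{SS} B. Simon and A. D. Sokal, Rigorous entropy-energy arguments, J. Stat. Phys. 25 (1981).
\bibitem{SU} P. Stefanov and G. Uhlmann, Stability estimates for the X-ray transform of tensor fields and boundary rigidity, Duke Math. J. 123 (2004).
\bibitem{You} L.-S. Young, Dimension, entropy and Lyapunov exponents, Ergodic Theory Dynam. Systems 2 (1982).
\end{thebibliography}

\end{document}
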